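\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Ac}{\mathcal A}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Db}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}[thm]{Main theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Kor\'anyi spherical maximal function on two-step nilpotent groups:\\ optimal range, endpoint and constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

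\begin{document}
\maketitle

\section*{Introduction}

The purpose of this paper is to find all the $L^p$ inequalities, the limiting one included, for the maximal function over Kor\'anyi spheres on a stratified group of step two. The tools are Fourier analysis in the radius and in the centre, and an inequality of Paley type for oscillatory integrals along the first layer.

\subsection*{Maximal functions}

In $\Rb^d$ the spherical maximal function is bounded on $L^p$ exactly when $p>p_d:=d/(d-1)$ \cite{St,B2}, with a norm bounded independently of $d$ \cite{SS}. For $d\ge3$ it maps $L^{p_d,1}$ into $L^{p_d,\infty}$ \cite{B1}. No smaller Lorentz space can serve as target, because the maximal function of the indicator of a ball decays like $|x|^{1-d}$.

Consider now the Kor\'anyi spheres in a two-step group of topological dimension $d$. Cowling \cite{Co} obtained the range $p>p_d$ on the Heisenberg groups. Schmidt \cite{Sc} treated hypersurfaces with nonvanishing rotational curvature, which covers the groups of type~H (see the account in \cite{F2}). On the free two-step group $N_{v,2}$ with $v\ge3$ generators this curvature has zeros. There, with $z=v(v-1)/2$, Fischer proved boundedness for $p>2h/(2h-1)$, in two versions:
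\begin{itemize}
\item for $v>4$, with $h=\min(v+1,\lfloor (z-1)/4\rfloor)$ \cite[Th\'eor\`eme 1]{F1};
\item for $v\ge4$, with $h$ the largest integer below $z/2-1$ \cite{F2}.
\end{itemize}
Both require $p'<z-2$, whereas $p>p_d$ means $p'<z+v$. We know of no later improvement. On the Heisenberg groups, Srivastava \cite{Sr} proved $L^p\to L^q$ estimates, including restricted weak type bounds at $p=p_d$, when the radii are confined to $[1,2]$.

Spheres lying in the first layer give a different maximal function, introduced in \cite{NT}. Its optimal range was found on the Heisenberg and M\'etivier groups in \cite{NaT,MS}, and by Ryu and Seeger \cite{RS} on all two-step groups whose first layer has dimension at least three. For its endpoint on the Heisenberg groups see \cite{JK}.

\paragraph{Our results.}
We obtain the optimal range $p>p_d$ for the Kor\'anyi spheres on every stratified group of step two. At the endpoint the maximal function maps $L^{p_d,1}$ into the \emph{strong} space $L^{p_d}$. This is false in Euclidean space, cannot be improved in the Lorentz scale, and to our knowledge is new even on the Heisenberg groups. Finally, as soon as $d\ge4$, the $L^p$ norm is bounded in terms of $p$ alone throughout the optimal range.

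The gain at the endpoint has a simple source. The part of the spherical mean of radius $t$ that oscillates $s$ times across the sphere acts mainly on horizontal frequencies $s/t$ and central frequencies $s/t^2$. These two numbers determine $t$, so one function cannot be extremal for many radii.

Several devices are borrowed. Bounding a supremum over radii by an integral in the dual variable is familiar from the discrete theory \cite{MSW}; the same frequency variable is used in \cite{Ch}. Our Paley inequality follows the classical proof through the Marcinkiewicz theorem, with an exceptional set as in Fefferman's work \cite{Fe}. The summation inequality \eqref{sum} is a form of the dyadic interpolation lemma of \cite{HNS}. Section~\ref{sec:dim} uses Stein's descent to subspaces \cite{SS}, which Zienkiewicz \cite{Zi} applied to balls in the Heisenberg groups.

\subsection*{Presentation of the paper and of the results}

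\paragraph{Organization.}
Section~\ref{sec:gen} contains notation and elementary estimates. In Section~\ref{sec:max} we prove Theorem~\ref{T1}, admitting two theorems on horizontal operators, which are established in Section~\ref{sec:hor}. Theorem~\ref{T2} is proved in Section~\ref{sec:dim}.

\paragraph{Statement of the results.}
Let $N$ be a stratified group of step two, identified with its Lie algebra $\Vc\oplus\Zc$. Here $\Zc=[\Vc,\Vc]\neq0$ is central, and
\[
(x,u)(y,w)=\big(x+y,\;u+w+\tfrac12[x,y]\big),\qquad \delta_r(x,u)=(rx,r^2u).
\]
Put $v=\dim\Vc$, $z=\dim\Zc$, $d=v+z$ and $Q=v+2z$. Any scalar products on $\Vc$ and $\Zc$ define a Kor\'anyi norm $|(x,u)|=(|x|^4+|u|^2)^{1/4}$. Let $\mu$ be the probability measure on the unit sphere $S_1$ for which
\[
\int_N f(g)\,dg=c_{v,z}\int_0^\infty\!\!\int_{S_1}f(\delta_rh)\,d\mu(h)\,r^{Q-1}dr .
\]
The spherical means and the spherical maximal function are
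\[
A_rf(g)=\int_{S_1}f(g\,\delta_rh)\,d\mu(h),\qquad \Ac f=\sup_{r>0}|A_rf| .
\]

\begin{thmi}[Inequalities for $\Ac$]\label{T1}
Let $N$ be any stratified group of step two, and $p_d=d/(d-1)$.
\begin{itemize}
\item[a)] We have $\|\Ac f\|_{L^{p_d}}\le C\|f\|_{L^{p_d,1}}$. If $d\ge5$, the constant depends only on $d$.
\item[b)] $\Ac$ is bounded on $L^p$ if and only if $p_d<p\le\infty$.
\item[c)] $\Ac$ is bounded from $L^{p_d,r_1}$ to $L^{p_d,r_2}$ if and only if $r_1\le1$ and $r_2\ge p_d$.
\end{itemize}
\end{thmi}

On $N_{v,2}$ the range is therefore $p>v(v+1)/(v(v+1)-2)$, for every $v\ge2$.

\begin{thmi}[Constants independent of the group]\label{T2}
For each $p>1$ there is a constant $C_p$ such that $\|\Ac f\|_p\le C_p\|f\|_p$ on every stratified group of step two with $d\ge4$ and $p>p_d$, for every choice of the scalar products.
\end{thmi}

The only groups with $d\le4$ are $\Hb^1$ and $\Hb^1\times\Rb$. Both restrictions on the dimension are necessary: see Subsection~\ref{sec:opt}.

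\section{Generalities}\label{sec:gen}

\subsection{Notation and auxiliary maximal functions}

We write $\Db=\{2^k:k\in\Zb\}$. Unless we say otherwise, the constant in $\lesssim$ depends only on $v$, $z$, the exponents and the cutoff functions. In particular it does not depend on the bracket.

Maximal inequalities will be proved for $f\in C_c(N)$. They pass to nonnegative lower semicontinuous functions by monotone convergence. They then pass to Borel functions, each of which is dominated by a lower semicontinuous function of comparable norm.

For $\eta\in\Zc^*$, define the skew map $J_\eta$ by $\langle J_\eta x,y\rangle=\eta([x,y])$. Since $[\Vc,\Vc]=\Zc$, the map $\eta\mapsto J_\eta$ is injective. An orthonormal basis $e_1,\dots,e_v$ of $\Vc$ gives left-invariant vector fields $X_1,\dots,X_v$.

The measure $\mu$ is a multiple of $\delta(1-|y|^4-|w|^2)$. It has a smooth positive density on $S_1$, and is invariant under $O(\Vc)\times O(\Zc)$. Its marginals on $\Vc$ and $\Zc$ have densities proportional to
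\begin{equation}\label{marg}
(1-|y|^4)_+^{z/2-1}\qquad\text{and}\qquad(1-|w|^2)_+^{v/4-1}.
\end{equation}

Let $\Mc_\Vc f(g)$ and $\Sc_\Vc f(g)$ be the suprema of the means of $y\mapsto|f(g(y,0))|$ over balls, respectively spheres, centred at the origin of $\Vc$. Define $\Mc_\Zc$ and $\Sc_\Zc$ in the same way with $w\mapsto|f(g(0,w))|$; these two are Euclidean operators on each fibre. In polar coordinates, $\Mc_\Vc$ is at most $v$ times an average of one-dimensional maximal functions along one-parameter subgroups. Hence $\|\Mc_\Vc f\|_q\lesssim\|f\|_q$ for $q>1$. We shall also meet
\[
\Kc f(g)=\sup_{r>0}\int_{|y|<1}|f(g(ry,0))|\,(1-|y|^4)^{-1/2}dy .
\]

\subsection{Oscillatory operators}

Let $a$ and $\beta$ be smooth amplitudes supported in $\{\frac12\le|y|\le3\}$ and $\{|w|\le5\}$. For $t>0$ and $s\in\Rb$ we define the horizontal and vertical operators
\[
H_{t,s}f(g)=\int_\Vc f(g(ty,0))\,e^{is|y|^4}a(y)\,dy,\qquad
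V_{t,s}f(g)=\int_\Zc f(g(0,t^2w))\,e^{is|w|^2}\beta(w)\,dw .
\]
They commute with each other and with central translations. All estimates below are uniform for amplitudes in a bounded subset of $C^\infty$.

To decompose the sphere, take a radial nonincreasing $\zeta\in C_c^\infty(\Vc)$, equal to $1$ for $|y|\le2$ and to $0$ for $|y|\ge3$, and put $a=\zeta-\zeta(2\,\cdot)$. Take $\beta_0=\beta_1$ equal to $1$ for $|w|\le4$. Take $\beta_2=\beta_3=\cdots$ equal to $1$ for $\frac34\le|w|\le4$ and to $0$ for $|w|\le\frac12$. Then $\chi(y,w)=\sum_{l\ge0}a(2^ly)\beta_l(w)$ equals $1$ almost everywhere on $\{1\le|(y,w)|\le2\}$. Set
\[
S^l_{t,s}f(g)=\iint f(g\,\delta_t(y,w))\,e^{is(|y|^4+|w|^2)}a(2^ly)\beta_l(w)\,dy\,dw .
\]
With the amplitudes $a$ and $\beta_l$ we have the factorization
\begin{equation}\label{fact}
S^l_{t,s}=2^{-lv}\,V_{t,s}\,H_{2^{-l}t,\,2^{-4l}s}.
\end{equation}

\begin{lem}[Removal of the supremum]\label{sup}
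For every bounded Borel function $f$,
\[
\esssup_{t\le r\le2t}|A_rf(g)|\lesssim\sum_{l\ge0}\int_\Rb|S^l_{t,s}f(g)|\,ds .
\]
\end{lem}

\begin{proof}
The image of the measure $f(g\,\delta_th)\chi(h)\,dh$ under $h\mapsto|h|^4$ has an integrable density $m$. By polar coordinates, $m(\rho)=\frac14c_{v,z}\,\rho^{Q/4-1}A_{t\rho^{1/4}}f(g)$ for almost every $\rho\in[1,16]$. Since $\int m(\rho)e^{is\rho}d\rho=\sum_lS^l_{t,s}f(g)$, Fourier inversion gives the result.
\end{proof}

Fix orthonormal coordinates on $\Zc$. For $b>0$ put
\[
[f]_b(g)=\Big(b^{-z}\int_{[-b,b]^z}|f(g(0,w))|^2dw\Big)^{1/2}.
\]

\begin{lem}[Vertical estimates]\label{vert}
For $1\le q\le2$ and $b\le t^2$,
\begin{align}
\|V_{t,s}f\|_q&\lesssim(1+|s|)^{-z/q'}\|f\|_q,\label{V1}\\
\|V_{t,s}f\|_q&\lesssim|s|^{-z/q'}\big(b|s|/t^2\big)^{-z(1/q-1/2)}\,\|[f]_b\|_q .\label{V2}
\end{align}
\end{lem}

\begin{proof}
We work on one fibre. The Fourier transform of $e^{is|w|^2}$ has modulus $C|s|^{-z/2}$ and $\hat\beta$ is integrable. This gives \eqref{V1} for $q=2$. The case $q=1$ is trivial and we interpolate.

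Partition $\Zc$ into cubes $W$ of side $b$. The function $V_{t,s}(f\one_W)$ is supported in a set of measure $O(t^{2z})$, so its $L^1$ norm is $\lesssim t^z|s|^{-z/2}\|f\|_{L^2(W)}$. Interpolation with the $L^2$ bound gives
\[
\|V_{t,s}f\|_q\lesssim|s|^{-z/2}t^{2z(1/q-1/2)}\Big(\sum_W\|f\|_{L^2(W)}^q\Big)^{1/q}.
\]
Since $\|f\|_{L^2(W)}\le b^{z/2}[f]_b$ on $W$, we obtain \eqref{V2}.
\end{proof}

\section{The spherical maximal function}\label{sec:max}

In this section $p=p_d$, so that $1<p<2$ and $p'=d$. For bounded Borel $f$ let $\Ac^\circ f=\esssup_{r>0}|A_rf|$. This operator is subadditive, ignores null sets, is bounded by $\|f\|_\infty$, and agrees with $\Ac$ on $C_c(N)$. Splitting a function along its dyadic level sets, we see that Theorem~\ref{T1}.a) follows from the next statement.

\begin{main}\label{main}
If $|f|\le\one_E$, then $\|\Ac^\circ f\|_p\le C|E|^{1/p}$. If $d\ge5$, then $C$ depends only on $d$.
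\end{main}

The proof rests on two theorems, which we admit until Section~\ref{sec:hor}.

\begin{thm}[Horizontal Paley inequality]\label{paley}
Let $1<q<2$, $\xi\in\Rb\setminus\{0\}$ and $L\ge0$. Let $\Omega$ be convolution with a finite measure $\nu$ on $\Zc$ such that $\hat\nu(\eta)=0$ whenever $\|J_\eta\|<L|\xi|$. Then
\[
\Big(\sum_{t\in\Db}|t^2\xi|^{v(q-1)}\,\|H_{t,t^2\xi}\,\Omega f\|_q^q\Big)^{1/q}
\lesssim(1+L)^{-5/(4q')}\,\|\nu\|\,\|f\|_q .
\]
\end{thm}

When $d\ge5$ we only use the case $L=0$, $\Omega=\mathrm{Id}$.

\begin{thm}[Horizontal maximal functions]\label{hormax}
Let $1<q\le2$. The operator $\Sc_\Vc$ is bounded on $L^q$ if $q'<v$, and $\Kc$ is bounded on $L^q$ if $q'<2v$. The bounds depend only on $v$ and $q$, and the hypothesis $[\Vc,\Vc]=\Zc$ is not needed.
\end{thm}

The boundedness of $\Sc_\Vc$ is the theorem of Ryu and Seeger \cite{RS}. We include it because it comes, with a uniform constant, from the argument needed for $\Kc$.

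\subsection{Plan of the proof}\label{sec:plan}

Constants coming from Propositions~\ref{layer} and~\ref{key} may depend on $N$ and its scalar products when $d\le4$.

\begin{defi}
A \emph{layer function} is a sum $f=\sum_{b\in\Db}f_b$ with $|f_b|\le\one_{E_b}$, where the sets $E_b$ are disjoint and measurable, each fibre $\{u:(x,u)\in E_b\}$ is a union of dyadic cubes of side $b$, and $f_b(x,\cdot)$ has integral zero on each of these cubes.
\end{defi}

\begin{prop}\label{layer}
Every layer function satisfies $\|\Ac^\circ f\|_p^p\lesssim\sum_b|E_b|$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}, admitting Proposition~\ref{layer}]
Let $|E|<\infty$ and $n\ge1$. In almost every fibre, select the maximal dyadic cubes in which $E$ has density greater than $2^{-n}$. Their union $O_n$ satisfies $|O_n|\le2^n|E|$, and $E\subset O_1\subset O_2\subset\cdots$ up to null sets.

Let $\varphi_n$ be equal to the mean of $f$ on each selected cube and to $0$ outside $O_n$, and let $\varphi_0=f$. Then $|\varphi_n|\le2^{z-n}$, so $f=\sum_{n\ge1}(\varphi_{n-1}-\varphi_n)$ in $L^\infty$. Sorting the cubes of $O_n$ by size shows that $2^{n-z-2}(\varphi_{n-1}-\varphi_n)$ is a layer function with $\bigcup_bE_b=O_n$. Therefore
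\[
\|\Ac^\circ f\|_p\lesssim\sum_n2^{-n}(2^n|E|)^{1/p}\lesssim|E|^{1/p}.\qedhere
\]
\end{proof}

From now on $f$ is a layer function and $E=\bigcup_bE_b$. The essential estimate concerns a single size of cubes.

\begin{prop}\label{key}
There are $c\in(0,\frac12]$ and a compact neighbourhood $I\subset(1,2)$ of $p$, depending only on $v$ and $z$, with the following property. Put $\omega(\tau)=\min(|\tau|,|\tau|^{-1})^c$. For $q\in I$, $l\ge0$, $b\in\Db$ and $\xi\ne0$,
\[
\Big(\sum_{t\in\Db,\ t^2\ge b}|t^2\xi|^{d(q-1)}\,\|S^l_{t,t^2\xi}f_b\|_q^q\Big)^{1/q}
\lesssim2^{-cl}\,\omega(b\xi)\,|E_b|^{1/q}.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{layer}}\label{sec:layer}

We admit Proposition~\ref{key}. For radii $r\in[t,2t]$, $t\in\Db$, we treat separately the cubes with $b>t^2$ and those with $b\le t^2$.

\paragraph{Large cubes.}
Let $(y,w)\in S_1$, and suppose that $g\,\delta_r(y,w)$ lies in a cube of $E_b$ with $b>t^2$. This cube lies in the fibre of $g(ry,0)$, within distance $O(b)$ of that point. Hence
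\[
\Big|\sum_{b>t^2}f_b(g\,\delta_r(y,w))\Big|\lesssim\Mc_\Zc\one_E(g(ry,0)).
\]
By \eqref{marg}, the contribution of the large cubes to $\Ac^\circ f$ is $\lesssim\Mc_\Vc\Mc_\Zc\one_E$ if $z\ge2$, and $\lesssim\Kc\Mc_\Zc\one_E$ if $z=1$. In the second case $p'=v+1<2v$, so Theorem~\ref{hormax} applies. In both cases the $L^p$ norm is $\lesssim|E|^{1/p}$.

\paragraph{Small cubes.}
We apply Lemma~\ref{sup}, write $b=2^{-j}t^2$ with $j\ge0$, and substitute $s=2^j\tau$. The contribution of the small cubes is at most a constant times
\begin{equation}\label{G}
\sum_{l\ge0}\int_\Rb\sum_{j\ge0}G_j^{l,\tau}\,d\tau,\qquad
G_j^{l,\tau}=2^j\sup_{t\in\Db}\big|S^l_{t,2^j\tau}f_{2^{-j}t^2}\big| .
\end{equation}
Choose $q_-<p<q_+$ in $I$ with $|1-d/q_\pm'|\le c/2$. Put $\theta_j=2^{-j(d-1)}$, so that $\theta_j^{p-q}\,2^{jq}=2^{jd(q-1)}$. Let $q=q_\pm$. We bound the supremum in \eqref{G} by an $\ell^q$ sum and use Proposition~\ref{key} with $\xi=\tau/b$:
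\[
\sum_j\theta_j^{p-q}\|G_j^{l,\tau}\|_q^q
\le\sum_b\sum_{t^2\ge b}(t^2/b)^{d(q-1)}\|S^l_{t,t^2\tau/b}f_b\|_q^q
\lesssim B^q|E|,
\]
where $B=2^{-cl}|\tau|^{-1}\omega(\tau)^{1/2}$.

For nonnegative numbers $x_j$ we have
\begin{equation}\label{sum}
\Big(\sum_jx_j\Big)^p\lesssim\sum_\pm\sum_j\theta_j^{p-q_\pm}x_j^{q_\pm}.
\end{equation}
Indeed, if the right side is $\Sigma^p$, then $x_j\le\Sigma\,(\theta_j/\Sigma)^{1-p/q_\pm}$. We use $q_+$ when $\theta_j\le\Sigma$ and $q_-$ otherwise, and sum two geometric series.

Apply \eqref{sum} to $x_j=G_j^{l,\tau}(g)/B$ and integrate over $N$. This gives
\[
\Big\|\sum_jG_j^{l,\tau}\Big\|_p\lesssim2^{-cl}|\tau|^{-1}\omega(\tau)^{1/2}|E|^{1/p}.
\]
The right side is integrable in $\tau$ and summable in $l$, which proves Proposition~\ref{layer}.

\subsection{Proof of Proposition~\ref{key}}\label{sec:key}

Write $\epsilon=2^{-l}$, $s=t^2\xi$ and $H_t=\epsilon^vH_{\epsilon t,\epsilon^4s}$. By \eqref{fact}, $S^l_{t,s}=V_{t,s}H_t$. Since $\epsilon^4s=(\epsilon t)^2\epsilon^2\xi$, we may apply Theorem~\ref{paley} with $\epsilon^2\xi$ in place of $\xi$. For any admissible $L$ and $\Omega$ with $\|\nu\|\lesssim1$, it gives
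\begin{equation}\label{P}
\Big(\sum_t|s|^{v(q-1)}\|H_t\Omega F\|_q^q\Big)^{1/q}\lesssim\Gamma\|F\|_q,\qquad
\Gamma=\epsilon^{v-4v/q'}(1+L)^{-5/(4q')}.
\end{equation}
By the Marcinkiewicz--Zygmund theorem, a bounded linear operator between $L^q$ spaces extends with the same norm to functions with values in a Hilbert space. We apply this to $g\mapsto F(g(0,\cdot))\in L^2([-b,b]^z)$. It follows that \eqref{P} remains true with $[H_t\Omega F]_b$ and $[F]_b$ in place of $H_t\Omega F$ and $F$.

\paragraph{The case $b|\xi|\ge1$.}
By \eqref{V2},
\begin{equation}\label{C1}
|s|^{z/q'}\|S^l_{t,s}\Omega f_b\|_q\lesssim(b|\xi|)^{-z(1/q-1/2)}\,\|[H_t\Omega f_b]_b\|_q .
\end{equation}
Moreover $\|[f_b]_b\|_q^q\lesssim|E_b|$, because $[f_b]_b$ is bounded and is supported in the union of the tripled cubes.

\paragraph{The case $b|\xi|<1$.}
We use the cancellation of $f_b$. On each cube, average $f_b$ successively in the coordinates $u_1,\dots,u_z$. The difference between the $(k-1)$-th and the $k$-th average has integral zero in $u_k$. Taking primitives, we get $f_b=b\sum_k\partial_{u_k}F_k$ with $|F_k|\le2\cdot\one_{E_b}$. Integration by parts then gives, for any $\xi$,
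\begin{equation}\label{div}
V_{t,s}f_b=\frac{b(1+|s|)}{t^2}\sum_{k=1}^zV^k_{t,s}F_k .
\end{equation}
Here the $V^k_{t,s}$ are vertical operators whose amplitudes are bounded in $C^\infty$ and supported in the support of $\beta_l$. We apply \eqref{V1}, distinguish $|s|\ge1$ from $|s|<1$, and use $b\le t^2$. This yields
\begin{equation}\label{C2}
|s|^{z/q'}\|S^l_{t,s}\Omega f_b\|_q\lesssim(b|\xi|)^{\min(1,z/q')}\sum_k\|H_t\Omega F_k\|_q .
\end{equation}

For $c$ small, \eqref{P}, \eqref{C1} and \eqref{C2} prove the inequality of the proposition for the operators $S^l_{t,s}\Omega$, with $\Gamma$ in place of $2^{-cl}$. It remains to choose $\Omega$.

\paragraph{Conclusion for $d\ge5$.}
Take $\Omega=\mathrm{Id}$ and $L=0$. The exponent $v-4v/q'$ is positive for $q'$ near $d$, and the proof is complete. The same choice settles $l\le1$ in any dimension.

\paragraph{Conclusion for $d=3,4$.}
Now $z=1$ and $v=2$ or $3$, and we may assume $l\ge2$. Let $\Pi$ be the central Fourier multiplier with symbol $\pi(\eta/|\xi|)$, where $\pi$ is smooth, equal to $1$ for $|\eta|\le\frac14$ and to $0$ for $|\eta|\ge\frac12$. Since $\|J_\eta\|\ge c_N|\eta|$, the operator $\Omega=\mathrm{Id}-\Pi$ is admissible with $L=\frac14c_N\epsilon^{-2}$. Thus $\Gamma\lesssim\epsilon^{v-(4v-5/2)/q'}$. At $q'=d$ this exponent equals $\frac16$ if $v=2$ and $\frac58$ if $v=3$, so it is positive nearby.

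There remains $S^l_{t,s}\Pi$. The symbol of $V^k_{t,s}$ is an oscillatory integral over $|w|\ge\frac12$ with phase $t^2(\xi|w|^2+\eta(w))$. For $|\eta|\le|\xi|/2$ the gradient of this phase is at least $|s|/2$. So for $|s|\ge1$ the symbol of $\Pi V^k_{t,s}$, as a function of $t^2\eta$, is rapidly decreasing in $s$ together with all its derivatives. Hence the kernel of $\Pi V^k_{t,s}$ has $L^1$ norm $\lesssim(1+|s|)^{-4}$, a bound which is trivial for $|s|\le1$. Shrinking $I$, we may assume $\frac12\le d/q'\le2$. Then \eqref{div} gives
\[
|s|^{d/q'}\|S^l_{t,s}\Pi f_b\|_q\lesssim\epsilon^v\frac b{t^2}\,\omega(s)\,|E_b|^{1/q}
\le\epsilon^v\Big(\frac b{t^2}\Big)^{1-c}\omega(b\xi)\,|E_b|^{1/q},
\]
which can be summed over $t^2\ge b$. Proposition~\ref{key} and Theorem~\ref{main} are proved.

\subsection{Optimality}\label{sec:opt}

The positive assertions of Theorem~\ref{T1}.b) and c) follow from a), by interpolation with $L^\infty$ and by the inclusions between Lorentz spaces. We turn to the negative ones.

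Let $B_j$ be the open Euclidean ball of radius $2^{-j}$ about the origin. If $1\le|g|\le2$ and $r=|g|$, the hypersurface $g\,\delta_rS_1$ passes through the origin. Hence $A_r\one_{B_j}(g)\ge c_N2^{-j(d-1)}$ for all $j\ge1$.

\paragraph{The source space.}
Let $f=\sum_{j=1}^K2^{j(d-1)}\one_{B_j}$. Then $\Ac f\ge c_NK$ on $\{1\le|g|\le2\}$. On the other hand $\|f\|_{L^{p,r_1}}\lesssim K^{1/r_1}$, and $\|f\|_q\lesssim K^{1/p}$ for $q\le p$. This excludes $r_1>1$, as well as boundedness on $L^q$ for $q\le p$.

\paragraph{The target space.}
Let $E$ be the union, for $j=1,\dots,K$, of $2^{jd}$ left translates of $B_j$, all far apart from one another. Then $|E|\approx K$, and $\Ac\one_E\ge c_N2^{-j(d-1)}$ on a set of measure $\gtrsim2^{jd}$ for each $j\le K$. Hence $\|\Ac\one_E\|_{L^{p,r_2}}\gtrsim c_NK^{1/r_2}$, while $\|\one_E\|_{L^{p,r_1}}\approx K^{1/p}$. This forces $r_2\ge p$.

\paragraph{The constants in dimensions $3$ and $4$.}
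Let $z=1$ and multiply the bracket by $\theta>0$, which amounts to changing the scalar product of $\Zc$. By Fatou's lemma, a bound that is uniform as $\theta\to0$ also holds for the zero bracket.

In that case take $f\in C_c$, nonnegative and equal to $1$ on a large fixed ball. Let $R\in\Db$ be large, $|x|\le R^{2/3}$, $R^2\le|u|\le2R^2$ and $r=|(x,u)|$. Above the ball $|y+x|\le1$, the sphere $\delta_rS_1$ consists of the two graphs $w=\pm(r^4-|y|^4)^{1/2}$. They have bounded slope, and one passes through $(-x,-u)$. So $\Ac f(x,u)\gtrsim R^{-v}$, and
\[
\|\Ac f\|_q^q\gtrsim\sum_RR^{2+2v/3-vq}.
\]
This series diverges for $v=3$, $q=\frac43$, and for $v=2$, $q\le\frac53$. Therefore the constant in Theorem~\ref{T1}.a) cannot depend only on $d$ when $d\le4$, and Theorem~\ref{T2} fails for $d=3$.

\section{Control of the horizontal operators}\label{sec:hor}

This section is devoted to Theorems~\ref{paley} and~\ref{hormax}. We shall use twice the following consequence of Schur's test: if $\sup_t\sum_{t'}\|T_tT_{t'}^*\|\le B$, then $\sum_t\|T_tF\|^2\le B\|F\|^2$.

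\subsection{$L^2$ estimates}

Here the bracket is arbitrary. The point of the first lemma is that a skew perturbation cannot make a positive definite Hessian degenerate.

\begin{lem}[Twisted convolution]\label{twist}
For every skew map $J$ and every $s\in\Rb$, the operator
\[
TF(x)=\int_\Vc F(x+y)\,e^{\frac i2\langle Jx,y\rangle}e^{is|y|^4}a(y)\,dy
\]
has norm $\lesssim(1+|s|)^{1-v/2}(1+|s|+\|J\|)^{-1}$ on $L^2(\Vc)$.
\end{lem}

\begin{proof}
The kernel of $TT^*$ at $(x,x-h)$ has the same modulus as
\[
k(h)=\int e^{i\Psi(y)}a(y)\overline{a(y+h)}\,dy,\qquad
\Psi(y)=\tfrac12\langle Jh,y\rangle+s\big(|y|^4-|y+h|^4\big),
\]
and $k(h)=0$ for $|h|>6$. We have $\nabla\Psi=\frac12Jh-sBh$, where $B$ is the mean of the Hessian of $|\cdot|^4$ along the segment from $y$ to $y+h$. On the support of the integrand $B$ is bounded, and
\[
B\ge4\int_0^1|y+\theta h|^2d\theta\ge|y|^2\ge\tfrac14 .
\]
Since $\langle Jh,h\rangle=0$, taking the scalar product with $h$ gives $|\nabla\Psi|\ge\frac14|s||h|$. Consequently also $|Jh|\lesssim|\nabla\Psi|$.

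Thus $|\nabla\Psi|\gtrsim\Lambda:=|s||h|+|Jh|$, while all derivatives of $\Psi$ of positive order are $O(\Lambda)$. Integration by parts gives
\[
|k(h)|\lesssim(1+\Lambda)^{-v-1}\one_{|h|\le6}\lesssim(1+|Dh|)^{-v-1},\qquad D=(1+|s|)\,\mathrm{Id}+(J^*J)^{1/2}.
\]
By Schur's test, $\|T\|^2\le\|k\|_1\lesssim(\det D)^{-1}$. The largest singular value of a skew map is at least double, so $\det D\ge(1+|s|)^{v-2}(1+|s|+\|J\|)^2$.
\end{proof}

Under the Fourier transform in $\Zc$, the operators $H_{t,s}$ and $X_\alpha$ act on $L^2(\Vc)$ for each frequency $\eta$. We denote the corresponding operator norm by $\|\cdot\|_\eta$.

\begin{lem}\label{three}
Put $\lambda=1+|s|$ and $R=1+t^2\|J_\eta\|/\lambda$. Then:
\begin{itemize}
\item[a)] $\|H_{t,s}\|_\eta\lesssim\lambda^{-v/2}R^{-1}$;
\item[b)] $\|H_{t,s}X_\alpha\|_\eta=\|X_\alpha H_{t,s}^*\|_\eta\lesssim t^{-1}\lambda^{1-v/2}$;
\item[c)] if $|s|\ge1$ and $F$ is a Schwartz function on $\Vc$, then at frequency $\eta$
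\[
\|H_{t,s}F\|_2\lesssim\lambda^{-1-v/2}R^{-1}\Big(\|F\|_2+t\sum_\alpha\|X_\alpha F\|_2\Big).
\]
\end{itemize}
\end{lem}

\begin{proof}
After a dilation, $H_{t,s}$ is the operator of Lemma~\ref{twist} with $J=t^2J_\eta$. This gives a). The group law shows that, at frequency $\eta$,
\begin{equation}\label{der}
t\,(X_\alpha f)(g(ty,0))=\Big(\partial_{y_\alpha}+\tfrac i2\langle t^2J_\eta y,e_\alpha\rangle\Big)\big[f(g(ty,0))\big].
\end{equation}
Integrating by parts, we see that $tH_{t,s}X_\alpha$ is a horizontal operator whose amplitude is $O(\lambda R)$ in $C^\infty$. So b) follows from a).

Since $\langle J_\eta y,y\rangle=0$, \eqref{der} also gives
\[
y\cdot\nabla_y\big[f(g(ty,0))\big]=t\sum_\alpha y_\alpha(X_\alpha f)(g(ty,0)).
\]
Write $e^{is|y|^4}=(4is|y|^4)^{-1}\,y\cdot\nabla_ye^{is|y|^4}$, integrate by parts and use a). This proves c).
\end{proof}

\subsection{Proof of Theorem~\ref{hormax}}

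Take an amplitude $0\le a\le1$ equal to $1$ for $\frac34\le|y|\le2$, and put $M_sf=\sup_{t\in\Db}|H_{t,s}f|$. We claim that, for $1<q\le2$ and $\varepsilon>0$,
\begin{equation}\label{lac}
\|M_sf\|_q\lesssim(1+|s|)^{\varepsilon-v/q'}\|f\|_q .
\end{equation}

Let $\kappa(s)=\int e^{is|y|^4}a\,dy\big/\int a\,dy$, which decreases rapidly, and let $T_t=H_{t,s}-\kappa(s)H_{t,0}$. The kernel of $T_t$ has integral zero, and $\|F(\cdot\,(ty,0))-F\|_2\le t|y|\sum_\alpha\|X_\alpha F\|_2$. Hence $\|T_tF\|_2\lesssim t\sum_\alpha\|X_\alpha F\|_2$. With Lemma~\ref{three}.a), b) and $v\ge2$, we get
\[
\|T_tT_{t'}^*\|\lesssim\min(\lambda^{-v},\,t/t')\qquad(t\le t').
\]
So $\sum_t\|T_tf\|_2^2\lesssim\lambda^{-v}\log(1+\lambda)\|f\|_2^2$. We also have $M_sf\lesssim\Mc_\Vc f$ for every $s$. Used with $s=0$, this completes the proof of \eqref{lac} for $q=2$. Used with exponents close to $1$, it gives the general case by interpolation.

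Let $0\le f\in C_c(N)$ and $t\in\Db$. Let $m$ be the density of the image of $f(g(ty,0))a(y)\,dy$ under $y\mapsto|y|^4$. Its Fourier transform is $s\mapsto H_{t,s}f(g)$. Write a radius $r\in[t,2t]$ as $r=t\rho^{1/4}$ with $1\le\rho\le16$. The horizontal spherical mean of radius $r$ is comparable to $m(\rho)$. The integral defining $\Kc f(g)$ is $\lesssim\Mc_\Vc f(g)+m*k(\rho)$, where $k$ is $\rho_+^{-1/2}$ times a nonnegative cutoff equal to $1$ on $[0,16]$. Since $|\hat k(s)|\lesssim(1+|s|)^{-1/2}$, Fourier inversion gives
\[
\Sc_\Vc f\lesssim\int_\Rb M_sf\,ds,\qquad
\Kc f\lesssim\Mc_\Vc f+\int_\Rb(1+|s|)^{-1/2}M_sf\,ds .
\]
The theorem follows from \eqref{lac}. None of the constants involved depends on $z$.

\subsection{Proof of Theorem~\ref{paley}}

\paragraph{Normalizations.}
The statement does not involve the scalar product of $\Zc$. We may therefore use the one whose dual norm is the Hilbert--Schmidt norm of $J_\eta$. Then $|[x,y]|\le|x||y|$ and $\|J_\eta\|\approx|\eta|$, with constants depending only on $v$. After a dyadic dilation we may assume $1\le|\xi|<4$. We also assume $\|\nu\|=1$, and we now write $H_t=H_{t,t^2\xi}$.

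For $t<1$, Lemma~\ref{three}.a) and interpolation with $L^1$ give $\|H_t\Omega\|_{q\to q}\lesssim(1+t^2L)^{-2/q'}$. Since $v\ge2$,
\[
t^{2v/q'}(1+t^2L)^{-2/q'}\le t^{3/(2q')}(1+L)^{-5/(4q')},
\]
so these terms satisfy the required bound.

From now on $t\in\Db$ and $t\ge1$. On the set of pairs $(t,g)$ consider the measure $\sigma=\sum_tt^{-2v}dg$ and the function
\[
Uf(t,g)=t^{2v}H_tf(g).
\]
What remains to be estimated is comparable to $\|U\Omega f\|_{L^q(\sigma)}$.

Take an even $\phi\in C_c^\infty(\Zc)$ with integral $1$. Put $\phi_n=2^{nz}\phi(2^n\cdot)$, $\psi_0=\phi$, and $\psi_n=\phi_n-\phi_{n-1}$ for $n\ge1$. Let $\Delta_n$ be central convolution with $\psi_n$, so that $\sum_{n\ge0}\Delta_n=\mathrm{Id}$ strongly on $L^q$. We shall prove
\begin{align}
\|U\Delta_n\Omega f\|_{L^2(\sigma)}&\lesssim(2^n+L)^{-3/4}\|f\|_2,\label{U2}\\
\|U\Delta_nf\|_{L^{1,\infty}(\sigma)}&\lesssim(1+n)\|f\|_1 .\label{U1}
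\end{align}
By the Marcinkiewicz theorem, $U\Delta_n\Omega$ then has $L^q$ norm $\lesssim(1+n)(2^n+L)^{-3/(2q')}$. The sum of these bounds over $n$ is $\lesssim(1+L)^{-5/(4q')}$, as required.

\paragraph{The $L^2$ inequality.}
Put $T_t=t^vH_t$. In Lemma~\ref{three} we now have $\lambda\approx t^2$ and $R\approx R_\eta:=1+\|J_\eta\|$. For $t\ge t'$, parts c), a) and b) give
\[
\|T_tT_{t'}^*\|_\eta\lesssim R_\eta^{-1}t^{-2}(1+tt')\lesssim R_\eta^{-1}\,t'/t .
\]
Part a) alone gives $\|T_tT_{t'}^*\|_\eta\lesssim R_\eta^{-2}$. The geometric mean of these bounds is $R_\eta^{-3/2}(t'/t)^{1/2}$. Hence, at frequency $\eta$,
\[
\sum_t\|T_tF\|_2^2\lesssim R_\eta^{-3/2}\|F\|_2^2 .
\]
Since $\|Uf\|_{L^2(\sigma)}^2=\sum_t\|T_tf\|_2^2$, the operator $U$ is bounded on $L^2$. Moreover $|\hat\psi_n(\eta)|\lesssim\min(1,2^{-n}R_\eta)$, and $R_\eta\ge L$ wherever $\hat\nu\ne0$. This proves \eqref{U2}.

\paragraph{The weak $L^1$ inequality.}
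By homogeneity it is enough to show that $\sigma\{|U\Delta_nf|>2\}\lesssim(1+n)\|f\|_1$. Put $\alpha=2^{-nz}$.

The sets $\gamma\cdot([0,1)^v\times[0,1)^z)$, $\gamma\in\Zb^v\times\Zb^z$, partition $N$. For each $\gamma$, select the maximal dyadic cubes $C\subset[0,1)^v$ on which the function
\[
x\longmapsto\int_{[0,1)^z}|f(\gamma(x,u))|\,du
\]
has mean greater than $\alpha$. Each gives a plate $P=\gamma\cdot(C\times[0,1)^z)$. If $\rho_P$ is the side of $C$, then $\sum_P\rho_P^v\le\|f\|_1/\alpha$.

If $\rho_P=1$, let $f_P=f\one_P$. If $\rho_P<1$, let $f_P$ vanish off $P$, and on $P$ put
\[
f_P(\gamma(x,u))=f(\gamma(x,u))-\frac1{|C|}\int_Cf(\gamma(x',u))\,dx' .
\]
Then $\sum_P\|f_P\|_1\le2\|f\|_1$.

The good part $f_0=f-\sum_Pf_P$ satisfies $\|f_0\|_1\le\|f\|_1$, and $\int_{[0,1)^z}|f_0(\gamma(x,u))|\,du\le2^v\alpha$ for all $\gamma$ and almost all $x$. So $\|\Delta_nf_0\|_\infty\lesssim2^{nz}\alpha=1$, and $\|\Delta_nf_0\|_2^2\lesssim\|f\|_1$. The $L^2$ bound for $U$ gives
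\[
\sigma\{|U\Delta_nf_0|>1\}\lesssim\|f\|_1 .
\]

For the plates we claim
\begin{align}
\|H_t\Delta_nf_P\|_1&\lesssim\min(1,\,2^nt\rho_P)\,\|f_P\|_1,\label{canc}\\
|\operatorname{supp}H_t\Delta_nf_P|&\lesssim t^v(t\rho_P)^{v-1}\qquad\text{if }t\rho_P\ge1 .\label{supp}
\end{align}
We have $H_t\Delta_nf(g)=\int f(h)K(g^{-1}h)\,dh$, with
\[
K(y,w)=t^{-v}e^{i\xi|y|^4/t^2}a(y/t)\,\psi_n(w).
\]
Clearly $\|K\|_1\lesssim1$, which settles \eqref{canc} when $\rho_P=1$. Next, $\|X_\beta K\|_1+\|\nabla_wK\|_1\lesssim2^nt$ for $\beta=1,\dots,v$. If $h=\gamma(x,u)$ and $h'=\gamma(x',u)$ lie in $P$, then $h^{-1}h'=(x'-x,-\frac12[x,x'-x])$ has Euclidean length $O(\rho_P)$. Therefore
\[
\int|K(g^{-1}h)-K(g^{-1}h')|\,dg\lesssim2^nt\rho_P,
\]
and \eqref{canc} follows from the cancellation of $f_P$ in $x$.

For \eqref{supp}, a left translation moves $P$ into $\{|x|\lesssim\rho_P,\ |u|\lesssim1\}$. The support then consists of points
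\[
(x,u)(y,w)=\big(x',\,u+w+\tfrac12[x,x']\big),\qquad x'=x+y,\quad|x'|\lesssim t,\quad|w|\lesssim1 .
\]
For fixed $x'$, the vector $[x,x']$ has length $O(t\rho_P)$ and lies in $[\Vc,x']$. This space has dimension at most $v-1$, because $[x',x']=0$. So the fibre above $x'$ has measure $O((t\rho_P)^{v-1})$, and \eqref{supp} follows.

Let $\mathcal E$ be the union of the sets $\{t\}\times\operatorname{supp}H_t\Delta_nf_P$ over all pairs with $t\rho_P\ge1/\alpha$. By \eqref{supp},
\[
\sigma(\mathcal E)\lesssim\sum_P\ \sum_{t\rho_P\ge1/\alpha}\frac{\rho_P^v}{t\rho_P}\lesssim\alpha\sum_P\rho_P^v\le\|f\|_1 .
\]
By \eqref{canc}, the $L^1(\sigma)$ norm of $U\Delta_n\sum_Pf_P$ outside $\mathcal E$ is at most a constant times
\[
\sum_P\ \sum_{t\rho_P<2^{nz}}\min(1,2^nt\rho_P)\,\|f_P\|_1\lesssim(1+n)\|f\|_1 .
\]
Chebyshev's inequality gives \eqref{U1}. Theorem~\ref{paley}, and with it Theorem~\ref{T1}, is proved.

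\begin{rem}
For $\Omega=\mathrm{Id}$, Theorem~\ref{paley} remains true if $[\Vc,\Vc]$ is a proper subspace of $\Zc$, by Fubini's theorem. So for $d\ge5$ the proof of Theorem~\ref{T1} also applies when $\Zc$ is taken to be the whole centre of a two-step group.
\end{rem}

\section{Constants independent of the group}\label{sec:dim}

In this section we prove Theorem~\ref{T2}, and $p$ is again a free exponent.

\subsection{Fixed dimension}

\begin{prop}\label{fixed}
If $d\ge4$ and $p>p_d$, the norm of $\Ac$ on $L^p$ is bounded in terms of $d$ and $p$.
\end{prop}

\begin{proof}
For $d\ge5$, interpolate Theorem~\ref{T1}.a) with the $L^\infty$ bound.

Let $d=4$, so that $v=3$ and $z=1$, and let $q$ be slightly larger than $\frac43$. By the decomposition of Subsection~\ref{sec:plan} and interpolation, it suffices to prove $\|\Ac^\circ f\|_q\lesssim|E|^{1/q}$ for layer functions, uniformly in the bracket. The large cubes are treated as in Subsection~\ref{sec:layer}.

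For the small cubes we use \eqref{C1} and \eqref{C2} with $\Omega=\mathrm{Id}$. In place of \eqref{P} we use the bound $\|H_{t,s}\|_{q\to q}\lesssim(1+|s|)^{-v/q'}$, which follows from Lemma~\ref{three}.a), and its Hilbert-valued extension. With $s=2^j\tau$, the functions in \eqref{G} then satisfy
\[
\|G_j^{l,\tau}\|_q\lesssim2^j\,2^{-3l}(1+2^{-4l}|s|)^{-3/q'}\,|s|^{-1/q'}\,\omega(\tau)\,|E|^{1/q}.
\]
Since $q'<4$, the sum over $l$ is $\lesssim2^j|2^j\tau|^{-\kappa}\omega(\tau)|E|^{1/q}$, where $\kappa=\frac34+\frac1{q'}$. For $q$ close to $\frac43$ we have $1<\kappa<1+c$. We can therefore sum over $j\ge0$ and integrate in $\tau$.
\end{proof}

\subsection{Descent}

By interpolation with $L^\infty$ we may assume $p\le2$. Fix an integer $k>\max(p',3)$.

Suppose $v\ge k$. The uniform measure on a sphere of $\Vc$ is the average of the uniform measures on its sections by $k$-dimensional subspaces $\Vc'$. So $\Sc_\Vc f$ is at most the average of the functions $\Sc_{\Vc'}f$. Each $\Sc_{\Vc'}$ acts separately on the left cosets of the subgroup $\Vc'\oplus\Zc$. By Theorem~\ref{hormax}, the norm of $\Sc_\Vc$ on $L^p$ is thus bounded in terms of $k$ and $p$. The same holds for $\Sc_\Zc$ when $z\ge k$, by Stein's theorem in $\Rb^k$.

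Under $\mu$, once $y$ is given the variable $w$ is uniformly distributed on a sphere, and conversely. The marginal densities \eqref{marg} are radial and nonincreasing when $z\ge2$, respectively $v\ge4$. They are then convex combinations of normalized indicators of balls. For $0\le f\in C_c(N)$ we deduce
\[
\Ac f\le
\begin{cases}
\Sc_\Vc\Sc_\Zc f&\text{if }v\ge k,\ z\ge k,\\
\Mc_\Vc\Sc_\Zc f&\text{if }v<k,\ z\ge k,\\
\Mc_\Zc\Sc_\Vc f&\text{if }v\ge k,\ z<k.
\end{cases}
\]
In each line, both operators have $L^p$ norm bounded in terms of $k$ and $p$. In the remaining case $d<2k$, and Proposition~\ref{fixed} applies. Since $k$ depends only on $p$, Theorem~\ref{T2} is proved.

\end{document}
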